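# The hyperboloidal Cauchy problem for the vacuum Einstein equations with generic data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generic hyperboloidal solutions of the vacuum constraint equations contain logarithms at infinity and are too singular for the conformal field equations. We prove that their developments nevertheless contain a piece of future null infinity. This holds in every spacetime dimension $n+1\ge4$, for every positive decay rate, and without smallness, corner or shear-free conditions. Polyhomogeneous data give a polyhomogeneous metric in Bondi–Sachs coordinates. In dimension $3+1$, the asymptotic shear of the data is both the coefficient of $r^{-1}\log r$ in the metric and the residue of a pole of the Bondi news at the initial cut. Small data in dimension $3+1$ have future complete developments, whether or not the shear vanishes.

## 1. Introduction

### 1.1 The problem and previous results

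Friedrich [12, 13] proved that hyperboloidal vacuum data which are smooth at conformal infinity develop a piece of smooth null infinity $\mathscr I$, and that small such data have future complete developments. Anderson and Chruściel [2] treated higher even spacetime dimensions.

Smooth data are exceptional. The solutions of the constraints constructed in [5, 6] are polyhomogeneous, and generically contain logarithms. Andersson and Chruściel [3] called the existence of a conformal completion for the development of such data "the most important unsolved mathematical problem of the present theory". They expected expansions in $r^{-j}\log^i r$ when a boundary tensor, the *shear*, vanishes. For nonzero shear, which is the generic case, they showed that there is no polyhomogeneous completion containing the boundary of the initial surface [3, 4]; see also [1]. Friedrich's survey [15] records that the evolution of general data near null infinity "has not been analysed yet".

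The closest results known to me are the following.

- Chruściel, MacCallum and Singleton [10] showed that polyhomogeneous Bondi expansions are formally consistent.
- Chruściel–Lengard [8] and Chruściel–Łęski [9] proved polyhomogeneity for semilinear wave equations and wave maps, as steps towards the Einstein equations. See also [18].
- Chruściel and Tagne Wafo [11] treated the harmonically reduced Einstein–Maxwell equations. They propagated weighted Sobolev regularity for $n+1\ge7$ and polyhomogeneity for $n+1\ge9$.
- Wang and Yuan [25] proved future stability for small perturbations of the Minkowski hyperboloid in Sobolev spaces of $\mathbb H^3$. Square integrability on $\mathbb H^3$ excludes nonzero shear.
- Other initial value problems are better understood. Polyhomogeneity is known for small asymptotically Euclidean data [16] and for scattering data near spacelike infinity [17]. Stability is known for slowly decaying asymptotically Euclidean data [20, 23]. A piece of $\mathscr I$ exists for large characteristic data with suitable decay [19].

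This paper solves the hyperboloidal problem, including the case of nonzero shear.

### 1.2 Setting

Let $(S,q)$ be a closed Riemannian manifold of dimension $n-1\ge2$. On the end $(z_0,\infty)\times S$ put
$$y=e^{-z},\qquad \mathring\gamma=dz^2+y^{-2}q .$$
We take components of tensors on the end in the frames $\mathring e_1=\partial_z$, $\mathring e_A=y\vartheta_A$, where $\vartheta_2,\dots,\vartheta_n$ is $q$-orthonormal. This identifies the tangent bundle with $\mathsf V=\mathbb R\oplus TS$. Let $D$ be the product connection on $\mathsf V$, and write $D_A=D_{\vartheta_A}$.

For $t\ge0$ put
$$\tau=e^t,\qquad \rho=1/\tau,\qquad u=\tau y/2,\qquad r=\tau/y,\qquad \mathcal R_T=\{t\ge0,\ u<T\}.$$
Thus $y=2u\rho$. The model metric is
$$\mathring g=-d\tau^2+\tau^2\mathring\gamma=-2\,du\,dr+r^2q .$$
In the coordinates $(u,\rho,\theta)$, with $\theta\in S$, the face $\rho=0$ is null infinity. The face $u=0$ is the blown-up corner where the initial surface meets null infinity, as in [9].

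Let $\mathcal A$ denote the smooth functions or tensors all of whose derivatives with respect to $\partial_t,\partial_z,D_A$ are bounded. Put $\mathcal A^b=y^b\mathcal A$.

We call $F\in\mathcal A$ *polyhomogeneous* if it has the following expansions at both faces. For every $m$, modulo $\rho^m\mathcal A$, it is a finite sum of terms
$$\rho^\lambda(\log\rho)^l F_{\lambda l}(u,\theta),\qquad \lambda\in\mathbb R,\quad l\in\mathbb N,\quad F_{\lambda l}\in\mathcal A ,$$
and the same holds with $\rho$ and $u$ exchanged. For functions on the initial surface this means an expansion in $y^\lambda\log^l y$.

**Definition.** Smooth vacuum data $(\Sigma,g_0,k_0)$ are *hyperboloidal of order* $\delta\in(0,1]$ if $\Sigma$ has an end as above on which
$$g_0-\mathring\gamma\in\mathcal A^\delta,\qquad k_0-\mathring\gamma\in\mathcal A^\delta .$$
Our sign convention is that $k_0$ is half the future normal derivative of the metric.

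The constant mean curvature data constructed from smooth seeds in [3, 5, 6] have order $1$ and are polyhomogeneous with integer exponents.

### 1.3 Results

**Theorem 1 (existence of null infinity).** *Let the data be hyperboloidal of order $\delta$, and let $0<b<\delta$. There is $T>0$ such that the following hold.*

*(a) The maximal development contains $\mathcal R_T$ as a Gaussian chart, with*
$$g=-d\tau^2+\tau^2\gamma,\qquad \gamma-\mathring\gamma\in u^\delta\rho^b\mathcal A\subset\mathcal A^b .$$

*(b) There are coordinates $(\hat u,\hat r,\hat\theta)$ on $\mathcal R_T$ with $\log(\hat u/u),\log(\hat r/r)\in\mathcal A^b$ and $\hat\theta-\theta\in\mathcal A^{1+b}$ in which, dropping hats,*
$$g=-V du^2-2e^{2\beta}du\,dr+r^2h_{AB}(d\theta^A-U^Adu)(d\theta^B-U^Bdu),\qquad \det h=\det q, \tag{1.1}$$
$$\beta,\quad h-q,\quad y^2V,\quad \tau U\ \in\ \mathcal A^b . \tag{1.2}$$
*Hence, with $x=1/r$,*
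$$x^2g=2\,du\,dx+q+O\big((ux)^{b/2}\big).$$
*So $x^2g$ extends continuously and nondegenerately to the null hypersurface $\mathscr I=\{x=0\}$. The curves of constant $(u,\theta)$ are future complete null geodesics.*

*The number $T$ depends only on the model end, on $\delta$ and $b$, and on bounds for finitely many derivatives of $y^{-\delta}(g_0-\mathring\gamma)$ and $y^{-\delta}(k_0-\mathring\gamma)$. The number of derivatives depends only on $n,\delta,b$.*

In Bondi coordinates, $t,\tau,\rho,y$ are defined from $u,r$ by the formulas above. Expansions in these coordinates refer to the region $\{t\ge1,\ u<T/2\}$.

**Theorem 2 (polyhomogeneity).** *Suppose also that the data are polyhomogeneous, with exponents in an additive group $G\subset\mathbb R$ containing $1$ and $(n-1)/2$. Then $\gamma$ and the quantities in (1.2) are polyhomogeneous. As $r\to\infty$, the fields $V,\beta,U,h$ have complete expansions in $r^{-\lambda}\log^l r$, with $\lambda\in G$ and with coefficients smooth in $(u,\theta)$ for $u>0$.*

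Data with integer exponents thus give integer powers of $1/r$ for odd $n$, and powers in $\frac12\mathbb Z$ for even $n$. This is the analogue for the Einstein equations of the main theorems of [9].

Now let $n=3$, and let the data have order $1$ and integer exponents. Write
$$g_0=\mathring\gamma+yg_1+o(y),\qquad k_0=\mathring\gamma+yk_1+o(y),\qquad \sigma=\big(k_1-\tfrac12g_1\big)^{\rm tf},$$
where tf denotes the trace-free part of the restriction to $TS$. The tensor $\sigma$ is the asymptotic shear of the ingoing null normals to the surfaces $z=\text{const}$.

**Theorem 3 (the role of the shear).** *For such data and every $\epsilon>0$, as $r\to\infty$ and locally uniformly in $u>0$,*
$$h=q+\frac{\sigma\log r+C(u,\theta)}{r}+O(r^{-2+\epsilon}),\qquad \beta,\,U=O(r^{-2+\epsilon}),\qquad V=\tfrac12{\rm Scal}_q+O(r^{-1+\epsilon}).$$
*As $u\to0$,*
$$C=\sigma\log 2u+g_1^{\rm tf}+O(u^{1-\epsilon}),\qquad \partial_uC=\frac{\sigma}{u}+O(u^{-\epsilon}).$$
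*Consequently the following are equivalent:*

1. *$\sigma=0$;*
2. *$x^2g$ is $C^1$ up to $\mathscr I\cap\{u>0\}$ in the coordinates $(u,x,\theta)$;*
3. *the radiated energy $\frac1{32\pi}\int_0^{T/2}\int_S|\partial_uC|^2$ is finite.*

This is consistent with the obstruction of [3, 4], because the term $\sigma x\log(2u/x)$ is singular at the initial cut $u=0$. Every later cut is polyhomogeneous.

Let $\gamma_H$ be the metric of $\mathbb H^3$. On its end take $q$ round and $y=2e^{-\text{dist}}$, where dist is the distance from an origin. Let $|F|_{k,\delta}$ be the $C^k$ norm of $y^{-\delta}F$ with respect to $\partial_z,D_A$ on the end, plus the $C^k$ norm on the remaining compact set.

**Theorem 4 (global existence).** *For every $\delta\in(0,1]$ there are $k$ and $\varepsilon>0$ with the following property. Let $(\mathbb H^3,g_0,k_0)$ be hyperboloidal vacuum data of order $\delta$ with*
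$$|g_0-\gamma_H|_{k,\delta}+|k_0-\gamma_H|_{k,\delta}\le\varepsilon .$$
*Then the maximal development is future causally geodesically complete. The Bondi coordinates and the conformal completion extend to $\mathscr I=(0,\infty)_u\times S^2$. For polyhomogeneous data, the expansions of Theorem 2 as $r\to\infty$ hold along all of $\mathscr I$.*

Theorem 4 is proved only for $n=3$, and makes no claim about regularity at timelike infinity.

### 1.4 Method

We evolve the physical metric in Gaussian coordinates, as in [25], using a frame and curvature system of the kind introduced in [14]. In the variables $(t,z)$ this system is a constant-coefficient system in $1+1$ dimensions, up to terms that gain a power of $y$. The key fact, Lemma 2, is that the constant-coefficient part is triangular and has nonnegative diagonal in every dimension.

We construct an approximate solution at the corner and correct it by a weighted energy estimate, as in Fuchsian theory [22]. Expansions are obtained by testing with dilation vector fields [21]. Their transport from the corner to $\mathscr I$ follows the pattern of [9, 16].

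We use two standard theories without proof. The first is local existence, geometric uniqueness and the maximal development for the vacuum equations [7]. The second is the local theory of quasilinear symmetric hyperbolic systems [24, Ch. 16]. This gives existence in $H^k$ for $k>n/2+1$, local uniqueness, Moser estimates, and continuation with persistence of regularity while the $C^1$ norm stays bounded.

## 2. Elementary facts about expansions

In the coordinates $(u,\rho,\theta)$ put
$$X=\rho\partial_\rho=-\partial_t-\partial_z,\qquad Y=u\partial_u=-\partial_z .$$
Say that $F\in\mathcal A$ has *depth* $m$ at $\rho=0$ if it has a finite expansion modulo $\rho^{m'}\mathcal A$ for every $m'<m$. Define depth at $u=0$ in the same way. Polyhomogeneity means infinite depth at both faces. Let $0<b\le1$.

**(P1)** $F$ has depth $m$ at $\rho=0$ if and only if, for each $m'<m$, there is a nonzero polynomial $P$ with real roots such that $P(X)F\in\rho^{m'}\mathcal A$. The exponents below $m'$ are among the roots. The same holds for $Y$ and $u$.

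In one direction, $(X-\lambda)^{l+1}$ annihilates $\rho^\lambda(\log\rho)^l F_{\lambda l}$. In the other, integrate the first-order factors of $P(X)$ one at a time.

**(P2)** Differentiation preserves depth. If $F,F'\in\mathcal A^b$ have depth $m$ at a face, then $FF'$ and $yF$ have depth $m+b$ there. This follows by multiplying the expansions.

**(P3)** Taking geometric means gives
$$u^a\mathcal A\cap\rho^m\mathcal A\subset u^{\nu a}\rho^{(1-\nu)m}\mathcal A,\qquad 0\le\nu\le1 .$$
Hence, if $F\in u^a\mathcal A$ is polyhomogeneous, its coefficients at $\rho=0$ lie in $u^{a'}\mathcal A$ for all $a'<a$. To see this, apply the inclusion to $P(X)F$ and then (P1) to $u^{-a'}F$.

Applying this statement to $Q(Y)F$, for polynomials $Q$, shows that the coefficients at $\rho=0$ have expansions in $u$. Their exponents are among those of $F$ at $u=0$.

**(P4)** A function which is polyhomogeneous modulo $\mathcal A^m$ for every $m$ is polyhomogeneous. By Taylor's formula, polyhomogeneous elements of $\mathcal A^b$ therefore remain polyhomogeneous when inserted into smooth functions. They also remain so under coordinate changes $\mathrm{id}+\Delta$ in $(t,z,\theta)$, where $\Delta\in\mathcal A^b$ is polyhomogeneous.

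The inverse change $\mathrm{id}+\Delta'$ is of the same type. Indeed, $\Delta'=-\Delta\circ(\mathrm{id}+\Delta')$ shows inductively that $\Delta'$ is polyhomogeneous modulo $\mathcal A^{jb}$ for every $j$.

**(P5)** The operator $IF=\int_t^\infty F\,dt'$, taken at fixed $(u,\theta)$, preserves $u^a\rho^m\mathcal A$ for $m>0$. It satisfies $XI=1$ and $YI=IY$. By (P1) and (P3), it preserves the polyhomogeneous elements of $\mathcal A^b$.

All these operations preserve the property that the exponents at $u=0$ lie in $G$.

## 3. The Einstein equations in Gaussian gauge

Let $\mathsf V$ be a Euclidean bundle of rank $n$ over an open subset of $\Sigma$, with a metric connection $D$ and local orthonormal bases $\mathbf e_i$. Give $\mathsf M=\mathbb R\mathbf e_0\oplus\mathsf V$ the Lorentz metric for which $\mathbf e_0$ is unit timelike. Norms and adjoints refer instead to the Euclidean metric for which $\mathbf e_0,\mathbf e_i$ are orthonormal. Repeated spatial indices are summed.

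Let $\mathcal W$ be the bundle of trace-free algebraic curvature tensors on $\mathsf M$. Define the boosts $K_i\in\mathfrak{so}(\mathsf M)$ by
$$K_i\mathbf e_0=\mathbf e_i,\qquad K_i\mathbf e_j=\delta_{ij}\mathbf e_0 .$$
They act on tensors as derivations, are symmetric, and preserve $\mathcal W$. For a unit vector $\xi$, the eigenvalues of $\xi_iK_i$ on two-forms are $0,\pm1$. On $\mathcal W$ they therefore lie in $\{0,\pm1,\pm2\}$.

Let $g=-d\tau^2+\tau^2\gamma$ be a vacuum metric. Identify its tangent bundle with $\mathsf M$ so that $\mathbf e_0=\partial_\tau$ and $t$-independent sections are parallel along $\partial_\tau$. Define
$$e_i=\tau\mathbf e_i,\qquad \nabla_{e_i}=D_{e_i}+\Gamma_i,\qquad \Gamma_i\mathbf e_0=(\delta_{ij}+\kappa_{ij})\mathbf e_j,\qquad W=\tau^2\,{\rm Riem}.$$
Let $W_{0i}=\tau^2R(\mathbf e_0,\mathbf e_i)\in\mathfrak{so}(\mathsf M)$. Then
$$\begin{aligned}
\partial_te_i&=-\kappa_{ij}e_j,\\
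\partial_t\Gamma_i&=-\kappa_{ij}\Gamma_j+W_{0i},\\
\partial_tW&=-\tfrac12K_i(D_{e_i}+\Gamma_i)W+2W .
\end{aligned}\tag{3.1}$$

The first equation says that the torsion vanishes on $(\partial_t,e_i)$. The second is the definition of $R(\partial_t,e_i)$. For the third, note that any two-form $F$ satisfies, in the frame $\mathbf e_a$,
$$(\nabla_0F+K_i\nabla_iF)_{0j}=-\nabla^aF_{aj},\qquad (\nabla_0F+K_i\nabla_iF)_{jl}=(dF)_{0jl}.$$
A vacuum curvature tensor is closed and divergence-free in each pair of indices. Adding the identities for the two pairs gives $(2\nabla_0+K_i\nabla_i){\rm Riem}=0$, which is the third equation.

We now regard (3.1) as a system for unknowns $(e,\Gamma,W)$, with $W\in\mathcal W$. It is symmetric hyperbolic. Where the $e_i$ are independent, declaring them orthonormal defines $\gamma$, and hence $g$. By the eigenvalue bound above, every $g$-spacelike hypersurface is spacelike for the system.

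**Lemma 1.** *Let $(e,\Gamma,W)$ be a smooth solution of (3.1) on a relatively open subset of $[0,\infty)\times\Sigma$. Assume that the $e_i$ are independent and that the initial values are induced by vacuum data. Let $F$ be a smooth function with $\partial_tF>|d_\Sigma F|_\gamma$, and suppose $\{F\le c\}$ is compact. Then $(\{F<c\},g)$ is a globally hyperbolic future vacuum development of its initial slice, with frame $e$, connection $\Gamma$ and rescaled curvature $W$.*

*Proof.* Call a point *good* if near it $g$ is vacuum and $(e,\Gamma,W)$ are the geometric quantities. The good set is open. It contains $\{t=0\}$, by local existence for the vacuum equations and local uniqueness for (3.1).

Suppose that $\{F\le c\}$ contains a bad point, and choose one, $p$, with least $F$. The level set $\mathcal H$ of $F$ through $p$ is spacelike, and its past side is good. By continuity the data induced on $\mathcal H$ satisfy the constraints. Local existence and geometric uniqueness give a smooth vacuum metric $g'$ near $p$ which equals $g$ on the past side.

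Continue the $\tau$-lines across $\mathcal H$ as $g'$-geodesics, and continue the frame by parallel transport. This gives Gaussian coordinates for $g'$, and thus a second solution of (3.1) which agrees with the first on the past side. By local uniqueness the two agree near $p$. So $p$ is good, a contradiction.

Finally, $F$ and $t$ decrease along past-directed causal curves. An inextendible such curve starting in $\{F<c\}$ stays in a compact set, so it reaches $t=0$. ∎

## 4. The model operator

On the end, use $\mathsf V$ and $D$ from §1.2. The Levi-Civita connection of $\mathring\gamma$ is $D_{\mathring e_i}+J_i$, where $J_1=0$ and
$$J_A\mathbf e_0=0,\qquad J_A\mathbf e_1=\mathbf e_A,\qquad J_A\mathbf e_B=-\delta_{AB}\mathbf e_1 .$$
Write
$$e_i=(\delta_{ij}+f_{ij})\mathring e_j,\qquad \Gamma_i=K_i+J_i+\kappa_{ij}K_j+\omega_i,\qquad W_{0i}=W'_{ij}K_j+W''_i ,$$
with $\omega_i,W''_i\in\mathfrak{so}(\mathsf V)$. Then (3.1) becomes
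$$\begin{aligned}
\partial_tW+\tfrac12K_1\partial_zW+\big(\tfrac12K_i(K_i+J_i)-2\big)W
&=-\tfrac12yK_AD_AW-\tfrac12f_{ij}K_iD_{\mathring e_j}W-\tfrac12K_i(\kappa_{ij}K_j+\omega_i)W,\\
\partial_t\kappa+\kappa-W'&=-\kappa^2,\\
\partial_t\omega_i+\kappa_{ij}J_j-W''_i&=-\kappa_{ij}\omega_j,\\
\partial_tf+\kappa&=-\kappa f .
\end{aligned}\tag{4.1}$$
For $\Phi=(W,\kappa,\omega,f)$ we abbreviate this as
$$\mathcal P\Phi=\mathcal N(\Phi),\qquad \mathcal P=\partial_t+\mathsf A\partial_z+\mathsf B,\qquad \mathcal N(\Phi)=\mathcal S^\mu(y,\Phi)D_\mu\Phi+\mathcal Q(\Phi,\Phi). \tag{4.2}$$
Here $D_\mu$ ranges over $\partial_z,D_A$. The matrices $\mathcal S^\mu$ are symmetric, are affine in each of $y$ and $\Phi$, and vanish at $(0,0)$. The term $\mathcal Q$ is bilinear. The endomorphisms $\mathsf A,\mathsf B$ are constant and $O(n-1)$-invariant, so they commute with $\partial_t,\partial_z,D$.

**Lemma 2.** *The bundle of unknowns has a parallel orthogonal splitting with the following properties. On each summand $\mathsf A$ is a scalar $c$. The map $\mathsf B$ is block lower triangular, and its diagonal blocks are scalars $d$. On each summand*
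$$|c|\le1,\qquad d\ge(n-1)\max(c,0).$$
*The space $\ker(1-\mathsf A)$ is a single summand, on which $d=n-1$.*

*Proof.* **Step 1.** We compute $\mathcal C=K_iK_i$ on $\mathcal W$. On a covariant tensor, $\mathcal C$ contributes a factor $n$ for each index $0$ and a factor $1$ for each spatial index. In addition, each pair of slots contributes twice the result of the substitution
$$(0,0)\mapsto(i,i),\qquad (0,j)\leftrightarrow(j,0),\qquad (j,l)\mapsto\delta_{jl}(0,0).$$
Put $E_{jl}=W_{0j0l}=W_{ijil}$. The curvature symmetries, including the first Bianchi identity in the second line, give
$$\begin{aligned}
(\mathcal CW)_{0j0l}&=2n\,E_{jl},\\
(\mathcal CW)_{0jkl}&=(n+3)W_{0jkl},\\
(\mathcal CW)_{ijkl}&=4W_{ijkl}+2(\delta_{ik}E_{jl}+\delta_{jl}E_{ik}-\delta_{il}E_{jk}-\delta_{jk}E_{il}).
\end{aligned}\tag{4.3}$$
Contracting the last line with $W_{ijkl}$ gives $4W_{ijkl}W_{ijkl}+8|E|^2$. So $\mathcal C\ge4$ on tensors that are even under $\mathbf e_0\mapsto-\mathbf e_0$, and $\mathcal C=n+3$ on odd tensors.

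Say that $W$ has *weight* $j$ if $K_1W=jW$. Time reflection reverses the weight. If $j\ne0$, then $W$ is orthogonal to its reflection, so its even and odd parts have equal norms. Hence
$$\langle\mathcal CW,W\rangle\ge4|W|^2\quad(j=0),\qquad \langle\mathcal CW,W\rangle\ge\tfrac{n+7}2|W|^2\quad(j\ne0). \tag{4.4}$$

**Step 2.** Put $N_A=K_A+J_A$, so that $K_A=\frac12(N_A+N_A^*)$. Direct calculation on $\mathsf M$ gives
$$[K_1,N_A]=-N_A,\qquad N_A^*N_A-N_AN_A^*=2(n-1)K_1 .$$
Thus $N_A$ lowers the weight by one and $N_A^*$ raises it by one. The $W$-block of $\mathsf B$ is
$$\mathsf B_0+\tfrac14N_AN_A,\qquad \mathsf B_0=\tfrac12K_1^2+\tfrac14N_A^*N_A-2 .$$
The map $\mathsf B_0$ is symmetric and preserves the weight, while $N_AN_A$ lowers it.

For $W$ of weight $j$,
$$\langle\mathcal CW,W\rangle=j^2|W|^2+\tfrac12\sum_A|N_AW|^2-\tfrac12(n-1)j|W|^2 .$$
Therefore
$$\langle\mathsf B_0W,W\rangle=\tfrac12\langle\mathcal CW,W\rangle+\big(\tfrac14(n-1)j-2\big)|W|^2 .$$
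By (4.4), $\mathsf B_0\ge0$ for $j=-1,0$, and $\mathsf B_0\ge\frac{n-1}2$ for $j=1$. For $j=-2$ we have $N_AW=0$, so $\mathsf B_0=0$. For $j=2$ we have $N_A^*W=0$, so $\mathsf B_0=n-1$.

**Step 3.** List the joint eigenspaces of $K_1$ and $\mathsf B_0$ by decreasing weight. On them $c=j/2$. Follow them by $\kappa,\omega,f$, for which $c=0$ and $d=1,0,0$ respectively. By (4.1), $\mathsf B$ is lower triangular in this order. The summands are $O(n-1)$-invariant, hence parallel. ∎

**Lemma 3.** *(i) Let $c\le1$ and $\mathcal T=\partial_t+c\partial_z+d=(1-c)Y-X+d$. Suppose that $(1-c)a+d>m$. If $\varphi$ is smooth on $\mathcal R_T$, with $\mathcal T\varphi\in u^a\rho^m\mathcal A$ and $\varphi|_{t=0}\in u^a\mathcal A$, then $\varphi\in u^a\rho^m\mathcal A$.*

*(ii) Let $0\le m<\min(a,n-1)$. The Cauchy problem for $\mathcal P$ on $\mathcal R_T$, with source in $u^a\rho^m\mathcal A$ and data in $u^a\mathcal A$, has a unique smooth solution. This solution lies in $u^a\rho^m\mathcal A$.*

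*Proof.* (i) Since $c\le1$, backward characteristics stay in $\mathcal R_T$ until they reach $t=0$. The function $u^{-a}\rho^{-m}\varphi$ satisfies a transport equation with bounded data, bounded source and damping constant $(1-c)a+d-m>0$. It is therefore bounded. The same argument applies after commuting with $\partial_z$ and $D$. The equation then bounds the $t$-derivatives.

(ii) Solve for the summands of Lemma 2 in order. On each of them $(1-c)a+d\ge\min(a,n-1)>m$, so (i) applies. ∎

## 5. Existence: proof of Theorem 1(a)

**Initial values.** At $t=0$ take $1+f=g_0^{-1/2}$. Then $f,\kappa\in\mathcal A^\delta$, and the Koszul formula gives $\omega\in\mathcal A^\delta$. The tensor $W$ is determined by the Gauss and Codazzi equations and by $W_{0j0l}=W_{ijil}$. Since $\mathring\gamma$ has curvature $-1+O(y^2)$, we get $W\in\mathcal A^\delta$. Thus $\Phi|_{t=0}\in\mathcal A^\delta$. It is polyhomogeneous with exponents in $G$ if the data are.

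**The weight.** Let $w=u^M\rho^b$. Then
$$w^{-1}\mathcal Pw=\partial_t+\mathsf A\partial_z+\mathsf B_M,\qquad \mathsf B_M=\mathsf B+M(1-\mathsf A)-b .$$
Split a vector as $v=v_++v'$, with $v_+\in\ker(1-\mathsf A)$ and $v'$ orthogonal to this kernel. On the orthogonal complement $\mathsf A\le\frac12$. By Lemma 2,
$$\langle\mathsf B_Mv,v\rangle\ge(n-1-b)|v_+|^2+\tfrac M2|v'|^2-C|v'||v| .$$
Fix $M\ge1$, depending only on $n$ and $b$, so that the right side is at least $c_0|v|^2$ for some $c_0>0$.

**An approximate solution.** Put $\Phi_{-1}=0$. Define $\Phi_j$ by $\mathcal P\Phi_j=\mathcal N(\Phi_{j-1})$, with the given initial values.

If $\Phi,\Phi'\in u^\delta\rho^b\mathcal A$ differ by an element of $u^a\rho^b\mathcal A$, then (4.2) gives $\mathcal N(\Phi)-\mathcal N(\Phi')\in u^{a+\delta}\rho^b\mathcal A$. By Lemma 3 and induction,
$$\Phi_j-\Phi_{j-1}\in u^{(j+1)\delta}\rho^b\mathcal A .$$
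Fix $j$ with $(j+2)\delta\ge M+1$. Then
$$\mathcal E:=w^{-1}\big(\mathcal N(\Phi_j)-\mathcal P\Phi_j\big)\in u\mathcal A .$$

**The correction.** For $\Phi=\Phi_j+w\Psi$, equation (4.2) reads
$$(\partial_t+\mathsf A\partial_z+\mathsf B_M)\Psi=\mathcal S^\mu(y,\Phi_j+w\Psi)D_\mu\Psi+\mathcal Z(\Psi)\Psi+\mathcal E . \tag{5.1}$$
The matrices $\mathcal S^\mu$ and $\mathcal Z$ are affine in $\Psi$. Their coefficients lie in $\mathcal A^b$, because $y,\Phi_j,w\in\mathcal A^b$.

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Multiply the right side of (5.1) by $\chi(u/T)$, and solve the resulting symmetric hyperbolic system on $\mathbb R_z\times S$ with $\Psi(0)=0$.

The derivatives of $\chi(u/T)$ in $t,z$ are bounded uniformly in $T$. On its support, $y\le4Te^{-t}$. So the cut-off coefficients have $C^k$ norms at most $C_kT^be^{-bt}$, and the cut-off source has $H^k(\mathbb R\times S)$ norm at most $C_kT$.

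The left side of (5.1) commutes with $\partial_z$ and $D$. Fix $k_*>n/2+1$. As long as $\|\Psi\|_{H^{k_*}}\le1$, integration by parts and the Moser estimates give, for all $k\ge k_*$,
$$\frac d{dt}\|\Psi\|_{H^k}\le\big(-c_0+C_kT^be^{-bt}\big)\|\Psi\|_{H^k}+C_kT .$$
Hence
$$\|\Psi(t)\|_{H^k}\le c_0^{-1}C_kT\exp(C_kT^b/b).$$
Choose $T$ so that this is at most $1/2$ for $k=k_*$. Then $\Psi$ exists for all $t\ge0$, and every $H^k$ norm is bounded. Sobolev embedding and the equation give $\Psi\in\mathcal A$. We have obtained a solution
$$\Phi\in u^\delta\rho^b\mathcal A$$
of (4.2) on $\mathcal R_T$.

**The solution is a vacuum metric.** For small $T$ the matrix $1+f$ is invertible, and $|dz|_\gamma=1+O(y^b)$. Both
$$d\log\big(ue^{-y^{b/2}}\big)=dt-\big(1-\tfrac b2y^{b/2}\big)dz\qquad\text{and}\qquad 2dt+dz$$
are then timelike. Apply Lemma 1 with
$$F=ue^{-y^{b/2}}+\epsilon e^{2t+z},\qquad c=T/2 .$$
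For small $T$, the set $\{F\le c\}$ is compact in $\mathcal R_T$. As $\epsilon\to0$, the sets $\{F<c\}$ increase to a globally hyperbolic vacuum development containing $\mathcal R_{T/2}$. It embeds in the maximal development. We rename $T/2$ as $T$.

Each of the $j+1$ iterations costs finitely many derivatives, and $j$ depends only on $n,\delta,b$. This gives the stated dependence of $T$. ∎

## 6. Polyhomogeneity in Gaussian gauge

Assume that the data are polyhomogeneous with exponents in $G$. We show that $\Phi$, and hence $\gamma$, is polyhomogeneous. Since $\Phi\in\mathcal A^b$, it has depth $b$ at both faces. By (P2), if $\Phi$ has depth $m$ at a face, then $\mathcal N(\Phi)$ has depth $m+b$ there.

**The corner.** Suppose that $\Phi$ has depth $m$ at $u=0$, with exponents in $G$. For $0<m'<m+b$, choose a nonzero polynomial $Q$ with roots in $G$ such that both $Q(Y)\mathcal N(\Phi)$ and $Q(Y)\Phi|_{t=0}$ lie in $u^{m'}\mathcal A$.

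The field $Y$ is tangent to $\{t=0\}$ and commutes with $\mathcal P$. Lemma 3(ii), with $\rho$-weight zero, gives $Q(Y)\Phi\in u^{m'}\mathcal A$. So $\Phi$ has depth $m+b$. By induction it has infinite depth at $u=0$, with exponents in $G$.

**Null infinity.** Suppose that $\Phi$ has depth $m$ at $\rho=0$. We treat its components $\varphi$ in the order of Lemma 2. Each satisfies
$$\mathcal T\varphi=F,\qquad \mathcal T=\mu Y-X+d,\qquad \mu=1-c ,$$
where $F$ is built linearly from $\mathcal N(\Phi)$ and the earlier components. We may therefore assume that $F$ has depth $m+b$. We must show that $\varphi$ does too.

Let $0<m'<m''<m+b$, and choose $P$ with $P(X)F\in\rho^{m''}\mathcal A$. If $\mu=0$, then $P(X)(d-X)\varphi\in\rho^{m''}\mathcal A$, and (P1) applies.

If $\mu>0$, choose $a>m'/\mu$. By (P3), choose $a_1\ge a$ so large that
$$u^{a_1}\mathcal A\cap\rho^{m''}\mathcal A\subset u^a\rho^{m'}\mathcal A .$$
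By the corner expansion, there is a nonzero polynomial $Q$ with real roots such that $Q(Y)\varphi\in u^{a_1}\mathcal A$. Put $\psi=P(X)Q(Y)\varphi$. Then
$$\psi\in u^{a_1}\mathcal A,\qquad \mathcal T\psi=Q(Y)P(X)F\in u^{a_1}\mathcal A\cap\rho^{m''}\mathcal A .$$
Lemma 3(i) gives $\psi\in\rho^{m'}\mathcal A$.

Since $Y=(X-d+\mathcal T)/\mu$, there is a polynomial $Q_1$ with
$$Q(Y)=Q\big((X-d)/\mu\big)+Q_1(X,Y)\,\mathcal T .$$
Therefore
$$Q\big((X-d)/\mu\big)P(X)\varphi=\psi-Q_1(X,Y)P(X)F\in\rho^{m'}\mathcal A .$$
By (P1), $\varphi$ has depth $m+b$. Induction shows that $\Phi$ is polyhomogeneous. ∎

## 7. Bondi coordinates: proof of Theorem 1(b)

Null geodesics of $\tau^{-2}g=-dt^2+\gamma$, parametrized by $t$, are trajectories of the Hamiltonian
$$H=|\zeta\,dz+\eta|_\gamma=\big|(1+f)(\zeta,y\eta)\big|,\qquad \eta\in T^*S .$$
Put $s=z-t=-\log2u$ and $Z=(s,\theta,\zeta,\eta)$. In these variables the Hamiltonian is $H-\zeta$.

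For $(\zeta,\eta)$ near $(1,0)$, the function $H-\zeta$ is smooth in $(y,f,\theta,\zeta,\eta)$ and vanishes when $y=f=0$. Its Hamiltonian vector field $\mathcal X$ is thus $O(e^{-b(s+t)})$, together with all derivatives.

For large $\hat s$, and in local coordinates on $S$, solve
$$Z(t)=\hat Z-\int_t^\infty\mathcal X(t',Z(t'))\,dt',\qquad \hat Z=(\hat s,\hat\theta,1,0). \tag{7.1}$$
The right side is a contraction with constant $O(e^{-b\hat s})$. By uniqueness, the solutions in different charts agree. Differentiating (7.1) gives $Z-\hat Z\in\mathcal A^b$ as a function of $(t,\hat s,\hat\theta)$. Since $\partial H/\partial\eta$ carries an additional factor $y$, we also have $\theta-\hat\theta\in\mathcal A^{1+b}$.

The map $(t,\hat s,\hat\theta)\mapsto(t,s,\theta)$ is $C^1$-close to the identity. After decreasing $T$, it defines new coordinates on $\mathcal R_T$. This decrease depends only on finitely many derivatives of $f$.

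The null covector $\alpha=\zeta\,dz+\eta-H\,dt$ is invariant under the flow, because $H$ is homogeneous of degree one in $(\zeta,\eta)$. In the coordinates $(t,\hat s,\hat\theta)$ it is therefore independent of $t$. Letting $t\to\infty$ shows that $\alpha=d\hat s$. So
$$\hat u=\tfrac12e^{-\hat s}$$
has null level sets, and $\hat\theta$ is constant along their generators.

In the frame $\mathring e_i$ we have $y\,\partial_{\hat\theta^A}-y\,\partial_{\theta^A}\in\mathcal A^{1+b}$. Hence
$$g(\partial_{\hat\theta^A},\partial_{\hat\theta^B})=r^2\big(\gamma(y\partial_{\theta^A},y\partial_{\theta^B})+\mathcal A^{1+b}\big). \tag{7.2}$$
Define $\hat r$ by requiring the determinant of (7.2) to equal $\hat r^{\,2(n-1)}\det q(\hat\theta)$. Then $\log(\hat r/r)\in\mathcal A^b$. So $\hat t=\frac12\log(2\hat u\hat r)$ differs from $t$ by an element of $\mathcal A^b$, and may replace $t$ as a coordinate. The metric now has the form (1.1).

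The hatted and unhatted coframes $(du/u,\ dr/r,\ d\theta/y)$ differ by a matrix in $1+\mathcal A^b$. So $\tau^{-2}(g-\mathring g)$, formed in the new coordinates, still has components in $\mathcal A^b$. This is (1.2), and the estimate for $x^2g$ follows because $y^2=2ux$.

The field $-\nabla u=e^{-2\beta}\partial_r$ is affinely geodesic and $\beta$ is bounded. Hence the generators are future complete. This proves Theorem 1. ∎

Suppose now that the data are polyhomogeneous. If $Z-\hat Z$ is polyhomogeneous modulo $\mathcal A^{jb}$, then by Taylor's formula the integrand in (7.1) is polyhomogeneous modulo $\mathcal A^{(j+1)b}$. By (P5), so is $Z-\hat Z$. Induction and (P4) show that the coordinate changes are polyhomogeneous. The quantities (1.2) are therefore polyhomogeneous, with exponents in $G$ at $u=0$.

## 8. The exponents and the shear

### 8.1 The leading part of the Ricci tensor

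The frame $(\partial_t,\partial_z,y\partial_{\theta^A})$ has constant structure functions, and $d\log\tau=dt$ has constant components in it. So the components of ${\rm Ric}(g)$ in this frame are fixed smooth functions of the components of $\tau^{-2}g$ and their first two frame derivatives. Each $\theta$-derivative comes with a factor $y$.

Suppose that $\tau^{-2}(g'-\mathring g)$ and $\tau^{-2}\dot g$ have components in $\mathcal A^b$. Taylor's formula gives
$${\rm Ric}(g'+\dot g)={\rm Ric}(g')+L\dot g+\mathcal A^b\cdot\big(\text{derivatives of order}\le2\text{ of }\tau^{-2}\dot g\big). \tag{8.1}$$
Here $L$ is the linearized Ricci operator of the flat metric $-2\,du\,dr+r^2\delta_{AB}d\theta^Ad\theta^B$ on $\theta$-independent perturbations. It is applied at each point of $S$, in a $q$-orthonormal basis. Also ${\rm Ric}(\mathring g)={\rm Ric}(q)$, whose frame components lie in $\mathcal A^2$.

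By $O(n-1)$ symmetry, $L$ does not mix scalar, vector and trace-free tensor parts. Let $\dot h$ be the trace-free part of $r^{-2}\dot g_{AB}$. This part is transverse and traceless, and $L$ acts on it through the scalar wave operator:
$$(L\dot g)^{\rm tf}_{AB}=-\tfrac12r^2\,\Box\dot h_{AB}=r^{2-\frac{n-1}2}\,\partial_u\partial_r\big(r^{\frac{n-1}2}\dot h_{AB}\big). \tag{8.2}$$
For a linearized Bondi perturbation $(\dot V,\dot\beta,\dot U,\dot h)$, the remaining components we need are the usual hypersurface equations:
$$\begin{aligned}
(L\dot g)_{rr}&=\tfrac{2(n-1)}r\,\partial_r\dot\beta,\\
(L\dot g)_{rA}&\propto r^{1-n}\,\partial_r\big(r^{n+1}\partial_r\dot U_A\big),\\
\delta^{AB}(L\dot g)_{AB}&=-(n-1)\,r^{3-n}\,\partial_r\big(r^{n-2}\dot V\big).
\end{aligned}\tag{8.3}$$
The first and third follow from the Ricci tensor of a warped product. The second is the Kaluza–Klein Maxwell operator for the potential $\dot U_A\,du$, up to a nonzero constant.

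### 8.2 End of the proof of Theorem 2

It remains to show that all powers of $r$ lie in $G$. Work on a compact interval of $u>0$. A term $r^{-\lambda}\log^lr$ is assigned *order* $\lambda$ if it occurs in $\beta$ or $h-q$, order $\lambda+1$ if it occurs in $V$, and order $\lambda-\frac12$ if it occurs in $U$. This is the decay rate of the corresponding frame component, so $L$ preserves order. By (1.2), all orders are positive.

Call a term *exceptional* if $\lambda\notin G$, and suppose such terms exist. Let $\lambda_*$ be their least order. Let $\dot g$ be the linearized Bondi perturbation formed by the exceptional terms of order $\lambda_*$. The condition $\det h=\det q$ makes its angular part trace-free. Let $g'$ be the metric of the form (1.1), without the determinant condition, built from the non-exceptional terms of order at most $\lambda_*$.

The coordinate components of ${\rm Ric}(g')$ contain only powers in $G$. Those of $L\dot g$ contain only powers outside $G$. By (8.1), all other contributions to ${\rm Ric}(g)=0$ have order greater than $\lambda_*$. Hence $L\dot g=0$.

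The kernels of the operators in (8.3) consist of integer powers of $r$. So $\dot\beta=\dot U=\dot V=0$, and $\dot h\ne0$ with $\lambda_*\notin G$. In particular $\lambda_*\ne(n-1)/2$, and (8.2) gives $\partial_u\dot h=0$. Thus
$$\dot h=r^{-\lambda_*}\sum_lc_l(\theta)\log^lr,\qquad r^{-\lambda_*}=(2u)^{\lambda_*}\rho^{2\lambda_*}.$$
Some coefficient of $h$ at $\rho=0$ is therefore a nonzero multiple of $u^{\lambda_*}$. The same argument applies on every larger interval, and we may choose the interval so that $\lambda_*$ is the least exceptional order for all $u$. So this holds down to $u=0$.

But by §7 and (P3), these coefficients have expansions in $u$ with exponents in $G$. This is a contradiction. ∎

### 8.3 Proof of Theorem 3

Take $n=3$, $\delta=1$, $b=3/4$ and $G=\mathbb Z$.

**At null infinity.** The least possible order is $1/2$, attained only by terms $r^{-1}\log^lr$ in $U$. Since ${\rm Ric}(\mathring g)$ has order $1$, these terms satisfy $L\dot g=0$. They vanish by (8.3).

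The terms of order $1$ then satisfy
$$L\dot g=-{\rm Ric}(q)=-\tfrac12{\rm Scal}_q\,q .$$
By (8.2) and (8.3), $\dot\beta=0$, $\dot V=\frac12{\rm Scal}_q$, and
$$\dot h=r^{-1}\sum_lC_l(u,\theta)\log^lr,\qquad \partial_uC_l=0\quad(l\ge1). \tag{8.4}$$
These conservation laws were found formally in [10]. It remains to determine the $C_l$.

**At the corner.** In Gaussian coordinates put $\phi=(\gamma-\mathring\gamma)^{\rm tf}$. It lies in $u\mathcal A$ and has integer exponents at $u=0$. Hence
$$\phi-y\,\phi_1(t,\theta)\in u^{2-\epsilon}\mathcal A$$
for some $\phi_1$. Equations (8.1) and (8.2), with $g'=\mathring g$, give
$$(\partial_t-\partial_z)(\partial_t+\partial_z+2)\phi\in\mathcal A^{3/2}.$$
The coefficient of $y$ in this relation is $(\partial_t+1)^2\phi_1=0$.

At $t=0$ we have $\gamma=g_0$ and $\partial_t\gamma=2(k_0-g_0)$. So $\phi_1(0)=g_1^{\rm tf}$ and $(\partial_t+1)\phi_1(0)=2\sigma$. Therefore
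$$y\,\phi_1=ye^{-t}\big(g_1^{\rm tf}+2\sigma t\big)=r^{-1}\big(g_1^{\rm tf}+\sigma\log2ur\big).$$

**Matching.** By (7.2) and the determinant condition, $h-q-\phi\in\mathcal A^{3/2}$. Evaluating $\phi$ at the hatted coordinates instead of the unhatted ones also changes it by an element of $\mathcal A^{3/2}$. So in Bondi coordinates
$$h-q-r^{-1}\big(g_1^{\rm tf}+\sigma\log2ur\big)\in u^{3/2}\mathcal A .$$
This difference is polyhomogeneous with integer exponents at $u=0$, so it lies in $u^{2-\epsilon}\mathcal A$ for every $\epsilon>0$. By (P3), so do its coefficients at $\rho=0$. Since $\rho^2=(2ur)^{-1}$, it follows that
$$C_0-g_1^{\rm tf}-\sigma\log2u,\qquad C_1-\sigma,\qquad C_l\ \ (l\ge2)$$
all lie in $u^{1-\epsilon}\mathcal A$. By (8.4), $C_1=\sigma$ and $C_l=0$ for $l\ge2$. This proves the expansions, with $C=C_0$.

Finally,
$$x^2g=2\,du\,dx+q+x(C-\sigma\log x)+O(x^{2-\epsilon}),$$
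and this expansion may be differentiated. So $x^2g$ is $C^1$ exactly when $\sigma=0$. Likewise, $\sigma/u+O(u^{-\epsilon})$ is square integrable exactly when $\sigma=0$. ∎

## 9. Global existence: proof of Theorem 4

Use §3 with $\mathsf V=T\mathbb H^3$ and with $D$ the Levi-Civita connection of $\gamma_H$. In this section $D_i$ denotes differentiation along a $\gamma_H$-orthonormal frame. We define $\Phi$ as in §4 relative to that frame, with $J_i=0$.

For $n=3$, the spatial components $W_{ijkl}$ are determined by their trace and equal the bracket in (4.3). Hence $\mathcal C=6$, and (3.1) becomes
$$\begin{gathered}
\partial_tW+\tfrac12K_iD_iW+W=-\tfrac12f_{ij}K_iD_jW-\tfrac12K_i(\kappa_{ij}K_j+\omega_i)W,\\
\partial_t\kappa+\kappa=W'-\kappa^2,\qquad \partial_t\omega_i=W''_i-\kappa_{ij}\omega_j,\qquad \partial_tf=-\kappa-\kappa f .
\end{gathered}\tag{9.1}$$

**Norms.** Put $b=\delta/2$ and $\mathsf c=\cosh(\text{dist})$. Let $\mathcal L^I$ denote products of Lie derivatives along a basis of Killing fields of $\mathbb H^3$. Define
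$$\|F\|_m^2=\sum_{|I|\le m}\int_{\mathbb H^3}|\mathcal L^IF|^2\,\mathsf c^{\,2b-2}\,d\mu_{\gamma_H}.$$

The Killing fields extend smoothly to the closed ball. Over the smooth functions, they generate all vector fields tangent to its boundary. This is seen from the translations and the dilation in the half-space model. On components in the standard orthonormal frame of the ball, a Lie derivative acts as the Killing field plus a smooth matrix.

So on the end, $\|F\|_m$ is equivalent to the $H^m(dz\,d\mu_q)$ norm of $y^{-b}F$. In particular,
$$\|DF\|_m\lesssim\|F\|_{m+1},\qquad |F|_{m-2,b}\lesssim\|F\|_m .$$
The local theory applies to $\mathsf c^{\,b}\Phi$, regarded as living on a manifold with a cylindrical end.

Fix $m\ge5$ so large that $m-2$ derivatives suffice in Theorem 1 with $(\delta,b)$ replaced by $(b,b/2)$. Take $k=m+2$. Since $b<\delta$, we have $\|\Phi(0)\|_m\le C\varepsilon$, and all higher norms are finite.

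**Energy estimate.** The Lie derivatives commute with $D$ and with the linear part of (9.1). For unit $\xi$ we have $|\xi_iK_i|\le2$. Also $|d\log\mathsf c|\le1$. Integration by parts therefore gives
$$\int\big\langle\tfrac12K_iD_iW+W,\ W\big\rangle\,\mathsf c^{\,2b-2}\ \ge\ \big(1-(1-b)\big)\int|W|^2\,\mathsf c^{\,2b-2}.$$

Apply $\mathcal L^I$, with $|I|\le m$, to the first equation of (9.1). The term $f_{ij}K_iD_j\mathcal L^IW$ is handled by integration by parts. In every other product, both factors carry at most $m$ derivatives, and one carries at most $m-2$. Thus
$$\begin{aligned}
\tfrac d{dt}\|W\|_m&\le(-b+C\|\Phi\|_m)\|W\|_m,\\
\tfrac d{dt}\|\kappa\|_m&\le(-1+C\|\Phi\|_m)\|\kappa\|_m+C\|W\|_m,\\
\tfrac d{dt}\|(\omega,f)\|_m&\le C\big(1+\|\Phi\|_m\big)\big(\|\kappa\|_m+\|W\|_m\big).
\end{aligned}$$
As long as $C\|\Phi\|_m\le b/2$, these inequalities give successively
$$\|W\|_m+\|\kappa\|_m\le C'\varepsilon e^{-bt/2},\qquad \|\Phi\|_m\le C'\varepsilon .$$
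For small $\varepsilon$ the bootstrap closes. The solution exists for all $t\ge0$, and all higher norms are finite at each time. Lemma 1, with $F=2t+\log\mathsf c$, shows that it is a vacuum development.

**Completeness.** The metrics $\gamma$ are uniformly equivalent to $\gamma_H$. Hence $\tau\to\infty$ along every future inextendible causal curve.

The second fundamental form $\mathrm{II}=\tau^{-1}(1+\kappa)$ of the slices is positive definite. Along an affinely parametrized causal geodesic with spatial velocity $v$, we thus have $\ddot\tau=-\mathrm{II}(v,v)\le0$. So $\tau$ grows at most linearly in the affine parameter, and the geodesic is future complete.

Every point to the future of $\Sigma$ in the maximal development lies on a timelike geodesic from $\Sigma$. Our solution is therefore the entire future development.

**All of null infinity.** For $t_1\ge0$, the metric $e^{-2t_1}g$ induces the data $(\gamma,\gamma(1+\kappa))$ on $\{t=t_1\}$. These data are hyperboloidal of order $b$. Their first $m-2$ weighted derivatives are bounded uniformly in $t_1$. If the original data are polyhomogeneous with exponents in $G$, then so are these, by §6.

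Theorem 1, and in the polyhomogeneous case Theorem 2, therefore apply to these data with a number $T$ independent of $t_1$. In the original variables, their conclusions hold on
$$\{t\ge t_1+1,\ u<Te^{t_1}/2\}.$$
The rescaled Bondi charts agree on overlaps, because a solution of (7.1) is determined by its limit at $t=\infty$. Letting $t_1\to\infty$ covers a neighbourhood of every cut $u>0$. ∎

## References

1. P. T. Allen, J. Isenberg, J. M. Lee, I. Stavrov Allen, *The shear-free condition and constant-mean-curvature hyperboloidal initial data*, arXiv:1506.06090.
2. M. T. Anderson, P. T. Chruściel, *Asymptotically simple solutions of the vacuum Einstein equations in even dimensions*, Comm. Math. Phys. 260 (2005).
3. L. Andersson, P. T. Chruściel, *On "hyperboloidal" Cauchy data for vacuum Einstein equations and obstructions to smoothness of "null infinity"*, Phys. Rev. Lett. 70 (1993); arXiv:gr-qc/9304019.
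4. L. Andersson, P. T. Chruściel, *On "hyperboloidal" Cauchy data for vacuum Einstein equations and obstructions to smoothness of Scri*, Comm. Math. Phys. 161 (1994).
5. L. Andersson, P. T. Chruściel, *Solutions of the constraint equations in general relativity satisfying "hyperboloidal boundary conditions"*, Dissertationes Math. 355 (1996).
6. L. Andersson, P. T. Chruściel, H. Friedrich, *On the regularity of solutions to the Yamabe equation and the existence of smooth hyperboloidal initial data for Einstein's field equations*, Comm. Math. Phys. 149 (1992).
7. Y. Choquet-Bruhat, R. Geroch, *Global aspects of the Cauchy problem in general relativity*, Comm. Math. Phys. 14 (1969).
8. P. T. Chruściel, O. Lengard, *Radiation fields*, Bull. Soc. Math. France 133 (2005).
9. P. T. Chruściel, S. Łęski, *Polyhomogeneous solutions of nonlinear wave equations without corner conditions*, J. Hyperbolic Differ. Equ. 3 (2006).
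10. P. T. Chruściel, M. A. H. MacCallum, D. B. Singleton, *Gravitational waves in general relativity XIV. Bondi expansions and the "polyhomogeneity" of Scri*, arXiv:gr-qc/9305021.
11. P. T. Chruściel, R. Tagne Wafo, *Solutions of quasi-linear wave equations polyhomogeneous at null infinity in high dimensions*, arXiv:1010.2387.
12. H. Friedrich, *Cauchy problems for the conformal vacuum field equations in general relativity*, Comm. Math. Phys. 91 (1983).
13. H. Friedrich, *On the existence of n-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure*, Comm. Math. Phys. 107 (1986).
14. H. Friedrich, *Hyperbolic reductions for Einstein's equations*, Class. Quantum Grav. 13 (1996).
15. H. Friedrich, *Peeling or not peeling — is that the question?*, Class. Quantum Grav. 35 (2018); arXiv:1709.07709.
16. P. Hintz, A. Vasy, *Stability of Minkowski space and polyhomogeneity of the metric*, Ann. PDE 6 (2020).
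17. I. Kadar, L. Kehrberger, *Scattering, polyhomogeneity and asymptotics for quasilinear wave equations from past to future null infinity*, arXiv:2501.09814.
18. O. Lengard, Ph.D. thesis, Université de Tours (2001).
19. J. Li, X.-P. Zhu, *On the local extension of the future null infinity*, arXiv:1406.0048.
20. J. Luk, S.-J. Oh, C. Warnick, *Stability of the Minkowski spacetime in Newman–Unti gauge*, arXiv:2606.31090.
21. R. B. Melrose, *The Atiyah–Patodi–Singer Index Theorem*, A K Peters (1993).
22. A. D. Rendall, *Fuchsian analysis of singularities in Gowdy spacetimes beyond analyticity*, Class. Quantum Grav. 17 (2000).
23. D. Shen, *Global stability of Minkowski spacetime with borderline decay*, arXiv:2611.36865.
24. M. E. Taylor, *Partial Differential Equations III*, Springer.
25. J. Wang, W. Yuan, *Global stability of the open Milne spacetime*, arXiv:2307.04405.
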